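\documentclass[11pt, reqno]{amsproc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\let\div\relax
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{On the growth of magnetic fields in fibered flows}
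\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the kinematic dynamo problem for steady incompressible flows that move linearly on a family of nested invariant tori. No Euclidean symmetry is assumed. We prove that, at magnetic diffusivity $\ve$, no such flow has growth rate larger than $C\ve^{1/3}$, and that this order is attained for all small $\ve$ once an explicit inequality holds on a single torus. On every fibered solid torus, the inequality holds for an open and dense set of flows. Almost all of the leading modes predicted by the formal theory of Soward and Gilbert--Ponty are shown to give true eigenvalues, and for axisymmetric flows we find the exact asymptotics of the growth rate. The proof averages over Diophantine tori and controls the others only through a count of resonances.
\end{abstract}

\section{Introduction}

A magnetic field $B$ in a conducting medium which moves with a steady, divergence-free velocity $u:\R^3\to\R^3$ evolves by the induction equation
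\begin{equation}\label{ind}
\pa_t B=L_\ve B:=\ve\Delta B-u\cdot\nabla B+B\cdot\nabla u,\qquad \div B=0 .
\end{equation}
The magnetic diffusivity $\ve>0$ is very small in most applications. We take $u$ Lipschitz and compactly supported, and let $L_\ve$ act on divergence-free fields in $L^2(\R^3)$. Its essential spectrum is $(-\infty,0]$, the rest of its spectrum consists of isolated eigenvalues, and the growth rate of \eqref{ind} is
\[
\Lambda(\ve)=\sup\{\Re\lambda:\lambda\in\operatorname{spec}L_\ve\}\geq 0 .
\]
The flow is a \emph{dynamo} if $\Lambda(\ve)>0$. It is a \emph{fast} one if $\Lambda(\ve)$ stays bounded below as $\ve\to0$, and a \emph{slow} one if $\Lambda(\ve)\to0$. Smooth fast dynamos have recently been constructed \cite{CSV}, and any such flow must stretch exponentially \cite{V,KY}. For integrable flows, the results of \cite{V,KY} leave open whether there is any growth, and at what rate. These are the questions we address.

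Let $\T=\R/2\pi\Z$ and let $(r,\theta)$ be polar coordinates for $x\in\R^2$. Let $X(x,\phi)$ be a smooth embedding into $\R^3$, with constant Jacobian, of a neighborhood of $\{r_0\le r\le1\}\times\T$. The image $\cM$ of this set is a solid torus if $r_0=0$ and a toroidal shell otherwise. It is filled by the level sets $S_\psi$ of $\psi=r^2/2$, on which $\vartheta=(\theta,\phi)$ are angles. We call $u$ \emph{fibered} if
\begin{equation}\label{fib}
u=\omega_1(\psi)\pa_\theta+\omega_2(\psi)\pa_\phi\quad\text{in }\cM,\qquad u=0\quad\text{outside }\cM,
\end{equation}
where $\omega=(\omega_1,\omega_2)$ is smooth and vanishes on $\pa\cM$. After multiplication by a cutoff in $\psi$, this is the form of a steady Euler flow near a regular toroidal level of its Bernoulli function \cite{AK}, and of an axisymmetric flow in a region of closed meridional streamlines.

The mechanism expected to act in such a flow goes back to Ponomarenko \cite{P}. The shear $v=\omega_1'\pa_\theta+\omega_2'\pa_\phi$ turns field normal to the tori into tangential field. Since the tori are curved, diffusion turns some of it back. A mode $e^{ik\cdot\vartheta}$ escapes phase mixing near a torus where $k\cdot\omega'=0$, and these effects balance when $|k|\sim\ve^{-1/3}$. To describe the predicted rate, write $\langle\cdot\rangle$ for the mean over $\vartheta$. For $\kappa\in\R^2$ with $\kappa\cdot\omega'(\psi)=0$, put $n=\kappa_1\nabla\theta+\kappa_2\nabla\phi$ and
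\begin{equation}\label{coef}
D=\langle|\nabla\psi|^2\rangle,\qquad W=\langle\nabla\psi\cdot n\rangle,\qquad G=\langle|n|^2\rangle-\frac{W^2}{D},\qquad \alpha=\langle\nabla^2\psi(n,v)\rangle .
\end{equation}
Gradients and Hessians are Euclidean, and $G\geq0$ by the Cauchy--Schwarz inequality. With principal square roots, set
\begin{equation}\label{zeta}
\zeta(\psi,\kappa)=\sqrt{-2i\alpha}-\sqrt{\tfrac i2D\,\kappa\cdot\omega''}-G,\qquad\text{so that}\qquad \Re\zeta=|\alpha|^{1/2}-\tfrac12|D\,\kappa\cdot\omega''|^{1/2}-G .
\end{equation}

\begin{defi}
An interior torus $S_\psi$, $\psi>0$, is \emph{nondegenerate} if $\omega\wedge\omega'\ne0$ and $\omega'\wedge\omega''\neq0$ at $\psi$. We let $\gamma_*$ be the supremum of $\Re\zeta(\psi,\kappa)$ over nondegenerate tori and $\kappa\perp\omega'(\psi)$, with $\gamma_*=0$ if there is no such torus. The flow satisfies the \emph{dynamo condition} if, on some nondegenerate torus,
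\begin{equation}\label{cond}
4|\alpha|>D\,|\kappa\cdot\omega''|\qquad\text{for }0\neq\kappa\perp\omega' .
\end{equation}
\end{defi}

Both sides of \eqref{cond} are homogeneous of degree one in $\kappa$, while $G$ is quadratic. So the dynamo condition is equivalent to $\gamma_*>0$.

For circular helical flows $u=\Omega(r)\pa_\theta+U(r)\pa_z$, condition \eqref{cond} reads $r|\Omega''/\Omega'-U''/U'|<4$. In that case \eqref{zeta} was derived formally by Gilbert \cite{G} and by Ruzmaikin, Sokoloff and Shukurov \cite{RSS}. Soward \cite{S} and Gilbert and Ponty \cite{GP} extended the formal theory to stream surfaces of general shape; see also \cite{CG}. G\'erard-Varet and Rousset \cite{GR} built approximate helical modes and deduced a nonlinear instability. The closest result to ours is due to Navarro-Fern\'andez and Villringer \cite{NV}, who proved that helical flows have eigenvalues with real part of order $\ve^{1/3}$. Helical flows have two Euclidean symmetries, which reduce \eqref{ind} to ordinary differential equations. To our knowledge, the predictions had not been proved for any flow with less symmetry. Our main result proves them with none.

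\begin{theorem}\label{main}
Let $u$ be fibered.
\begin{enumerate}
\item[(i)] There is $C>0$ such that, for all small $\ve$, every solution of \eqref{ind} satisfies
\[
\|B(t)\|_{L^2}\le C\ve^{-1/3}e^{C\ve^{1/3}t}\|B(0)\|_{L^2}.
\]
\item[(ii)] Let $S_{\psi_0}$ be nondegenerate, $\kappa_0\perp\omega'(\psi_0)$ and $\Re\zeta(\psi_0,\kappa_0)>0$. For $k$ with direction close to that of $\kappa_0$, let $\psi_k$ be the root of $k\cdot\omega'=0$ near $\psi_0$. There is a disc $\cK$ centered at $\kappa_0$ with the following property. For each $\eta>0$, and for all but $o(\ve^{-2/3})$ of the $k\in\Z^2$ with $\ve^{1/3}k\in\cK$, the operator $L_\ve$ has an eigenvalue $\lambda$ with
\begin{equation}\label{eig}
\big|\lambda+ik\cdot\omega(\psi_k)-\ve^{1/3}\zeta(\psi_k,\ve^{1/3}k)\big|\le\eta\,\ve^{1/3}.
\end{equation}
\end{enumerate}
Consequently,
\begin{equation}\label{rate}
\gamma_*\le\liminf_{\ve\to0}\ve^{-1/3}\Lambda(\ve)\le\limsup_{\ve\to0}\ve^{-1/3}\Lambda(\ve)\le C .
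\end{equation}
\end{theorem}

The proof is given in \S\ref{secmain}. It adapts the method of Drivas, Ginsberg and Grayer \cite{DGG} for heat conduction along fibered magnetic fields. They average over each torus to obtain an equation in $\psi$ alone. They justify it by an energy estimate in which the derivative along the field is inverted on Diophantine tori, and the remaining tori enter only through their small measure.

We do the same at each frequency. The new difficulty is that $L_\ve$ is far from normal, so an approximate eigenfunction need not lie near any eigenvalue (compare \cite{D}). In place of the measure of the bad tori, we use the number $N$ of pairs, each a Fourier mode and a thin layer of tori, on which the transport cannot be inverted. An approximate eigenfunction with error $e^{-CN}$ does produce an eigenvalue, by an argument in the spirit of \cite{SV,TZ}. A lattice point count shows that most modes have $N=O(\ve^{-1/6})$, and are separated from all other resonances by a gap across which they decay faster than $e^{-CN}$.

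Near the axis of a solid torus, the dynamo condition is almost automatic. This holds whatever the shape of the tori or the knot type of the axis.

\begin{cor}\label{generic}
Let $\cM$ be a solid torus. There are $c_1>0$ and $c_2\in\R$, depending only on $X$, such that the dynamo condition holds whenever
\begin{equation}\label{axis}
\omega\wedge\omega',\qquad\omega'\wedge\omega'',\qquad\omega_2',\qquad c_1\omega_1'+c_2\omega_2'
\end{equation}
are all nonzero at $\psi=0$. Hence, for an open and dense set of profiles $\omega$, there are $c,C>0$ with
\[
c\,\ve^{1/3}\le\Lambda(\ve)\le C\ve^{1/3}\qquad\text{for all small }\ve .
\]
\end{cor}

Our last result concerns vortex rings with swirl. We call a fibered flow \emph{axisymmetric} if $\pa_\phi$ generates the rotations about a fixed line. In this case the constant $\gamma_*$ is exact, and the dynamo condition is also necessary for growth of order $\ve^{1/3}$.

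\begin{theorem}\label{axi}
Let $u$ be fibered and axisymmetric. Suppose that $\omega_1\neq0$ wherever $\omega'\neq0$, and that nondegenerate tori are dense among those with $\omega'\ne0$. Then
\[
\lim_{\ve\to0}\ve^{-1/3}\Lambda(\ve)=\gamma_* .
\]
\end{theorem}

\begin{remark}
Without symmetry we do not know whether this limit exists. On a torus with closed streamlines the averaging is only partial, and such tori might carry modes with a larger constant. Flows with hyperbolic separatrices are not of the form \eqref{fib}, and we prove nothing about them.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{secmain}

Throughout, $h=\ve^{1/3}$ is small and $c,C$ denote positive constants independent of $h$. Extend $\psi$ to a smooth compactly supported function on $\R^3$, and extend $v$ by zero. Then
\begin{align*}
u\cdot\nabla B-B\cdot\nabla u&=\cT B-(B\cdot\nabla\psi)v,\qquad \cT B:=\omega_1[\pa_\theta,B]+\omega_2[\pa_\phi,B],\\
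\nabla\psi\cdot\Delta B&=\Delta(B\cdot\nabla\psi)-2\pa_{ij}\psi\,\pa_iB_j-B\cdot\nabla\Delta\psi ,
\end{align*}
where $\cT=0$ outside $\cM$. We treat $b=h^{-1}B\cdot\nabla\psi$ as a separate unknown. For $Y=(B,b)$ put $\cT Y=(\cT B,u\cdot\nabla b)$ and
\begin{equation}\label{P}
PY=h^2\Delta Y-h^{-1}\cT Y+\big(bv,\ -2h\,\pa_{ij}\psi\,\pa_iB_j-hB\cdot\nabla\Delta\psi\big).
\end{equation}
If $B$ solves \eqref{ind}, then $Y$ solves $\pa_tY=hPY$. For growing modes the converse also holds, so we may forget the constraints.

\begin{lemma}\label{constraint}
If $z$ is an eigenvalue of $P$ on $H^2(\R^3;\mathbb C^4)$ and $\Re z>0$, then $hz$ is an eigenvalue of $L_\ve$.
\end{lemma}

\begin{proof}
Let $(B,b)$ be an eigenfunction and $d=b-h^{-1}B\cdot\nabla\psi$. The first equation reads $zB=h^{-1}L_\ve B+dv$. Take its scalar product with $h^{-1}\nabla\psi$ and subtract from the second. This gives $zd=h^2\Delta d-h^{-1}u\cdot\nabla d$, and testing with $\bar d$ shows that $d=0$. Thus $B\ne0$ and $L_\ve B=hzB$. Finally $\div B$ solves the same scalar equation as $d$, so it vanishes.
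\end{proof}

\subsection{The averaged equation}
Fix $\psi_0$ and $\kappa_0$ as in (ii). Choose a small interval $J_0$ about $\psi_0$, and then a small disc $\cK$ about $\kappa_0$. Let $\cK'$ be the concentric disc of twice the radius. By nondegeneracy we can arrange the following. For $\kappa\in\cK'$, the root $\psi_\kappa$ lies in the middle half of $J_0$ and $\Re\zeta(\psi_\kappa,\kappa)\geq2\gamma_0$, with $\gamma_0>0$ fixed. Moreover, for one of the coordinate vectors $\mathbf e$ of $\R^2$,
\begin{equation}\label{nd}
|\kappa\cdot\omega''(\psi)|\ge c,\qquad|\mathbf e\cdot\omega'(\psi)|\ge c,\qquad|l\cdot\omega(\psi)|+|l\cdot\omega'(\tilde\psi)|\ge c|l|
\end{equation}
for all $\kappa\in\cK'$, $\psi,\tilde\psi\in J_0$ and $l\in\R^2$.

Given $k\in\Z^2$ with $\kappa=hk\in\cK$, put
\[
E(k)=k\cdot\omega(\psi_k),\qquad s=(\psi-\psi_k)/h,\qquad v_k=\omega'(\psi_k)\cdot\pa_\vartheta .
\]
We look for an eigenfunction of the form $Y^0=(f(s)v_k,\,qf(s))e^{ik\cdot\vartheta}$, with $q\in\mathbb C$ and eigenvalue $z=\zeta-iE(k)/h$. Since $k\cdot\omega'(\psi_k)=0$, Taylor expansion about $S_{\psi_k}$ gives
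\begin{equation}\label{expand}
(P-z)Y^0=(F^1v_k,F^2)e^{ik\cdot\vartheta}+O(h),
\end{equation}
where, with all coefficients evaluated on $S_{\psi_k}$,
\begin{gather*}
F^1=(H-\zeta+q)f,\qquad F^2=q(H-\zeta)f-2\nabla^2\psi(f'\nabla\psi+ifn,v_k),\\
H=|\nabla\psi|^2\pa_s^2+2i(\nabla\psi\cdot n)\pa_s-|n|^2-\tfrac i2(\kappa\cdot\omega'')s^2 .
\end{gather*}
To remove $F^1$ and $F^2$ by inverting $u\cdot\nabla$, we need their means to vanish. Note that
\begin{equation}\label{cancel}
\langle\nabla^2\psi(\nabla\psi,v_k)\rangle=\tfrac12\langle v_k\cdot\nabla|\nabla\psi|^2\rangle=0,\qquad \langle H\rangle=D\Big(\pa_s+\frac{iW}D\Big)^2-G-\tfrac i2(\kappa\cdot\omega'')s^2 .
\end{equation}
Take
\[
f=\exp\Big(-\frac{iW}{D}s-\frac{\sigma}{2}s^2\Big),\qquad\sigma=\sqrt{\frac{i\kappa\cdot\omega''}{2D}} .
\]
Then $\Re\sigma\ge c$ and $\langle H\rangle f=-(D\sigma+G)f$. The two solvability conditions become $\zeta=q-D\sigma-G$ and $q^2=-2i\alpha$, which is the origin of \eqref{zeta}. We make these choices, with $\Re q>0$, and write
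\[
z_k=\zeta(\psi_k,hk)-iE(k)/h .
\]

\begin{lemma}\label{quasi}
Let $0<a<1$ and suppose that
\begin{equation}\label{dio}
|l\cdot\omega(\psi_k)|\ge a|l|^{-2}\qquad\text{for all }l\in\Z^2\text{ with }0<|l|\le h^{-1/4}.
\end{equation}
If $h$ is small in terms of $a$, there is a smooth $Y\neq0$, supported in the layer $|\psi-\psi_k|<a\sqrt h$ of $\cM$, with
\[
\|(P-z_k)Y\|_{L^2}\le Ca^{-1}h\|Y\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The error $O(h)$ in \eqref{expand} is bounded by $h|f(s)|$ times a fixed polynomial in $|s|$, and we use the symbol in this sense. Each $F^j$ is $f(s)$ times a polynomial in $s$ whose coefficients are smooth in $\vartheta$. So the Fourier coefficients $F^j_l(s)$ decay faster than any power of $|l|$, and $F^j_0=0$. Put
\[
Y^1=h\sum_{0<|l|\le h^{-1/4}}\frac{(F^1_lv_k,F^2_l)}{il\cdot\omega(\psi_k)}\,e^{i(k+l)\cdot\vartheta}.
\]
By \eqref{dio}, $Y^1=O(h/a)$, and the same holds after applying $h\nabla$ once or twice. Also
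\[
(k+l)\cdot\omega(\psi)-E(k)=l\cdot\omega(\psi_k)+h\,O(|l||s|+s^2).
\]
It follows that $(P-z_k)Y^1=-(F^1v_k,F^2)e^{ik\cdot\vartheta}+O(h/a)$. Now multiply $Y^0+Y^1$ by a smooth cutoff in $(\psi-\psi_k)/(a\sqrt h)$. Since $f$ is Gaussian, the cutoff adds an error of relative size $O(e^{-ca^2/h})$.
\end{proof}

\subsection{The energy estimate}
Let $\chi$ be a cutoff equal to one on $\cM$ and supported in a small neighborhood of it. For $0<\mu\le1$ define the metric
\[
g=\mu^{-2}\Big(\chi\,\big(dx_1^2+dx_2^2+(r^2+\mu^4)\,d\phi^2\big)+(1-\chi)\,g_{\rm Euc}\Big).
\]
Set $|Y|^2=|B|_g^2+|b|^2$ and $|\nabla Y|^2=\sum_i|\pa_iB|_g^2+|\nabla b|^2$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the associated $L^2$ product and norm, with respect to Euclidean volume. For fixed $\mu$ this norm is equivalent to the usual one. On $\cM$, both $g$ and the volume are invariant under $\pa_\theta$ and $\pa_\phi$. Hence $\cT$ is skew-symmetric.

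\begin{lemma}\label{energy}
There is $C_0$, independent of $\mu$, such that for $h$ small in terms of $\mu$ and all $Y\in H^1$,
\[
\Re(PY,Y)\le-\tfrac12\|h\nabla Y\|^2+C_0\int\big(\mu+\mu^{-1}r|\omega'|\big)|Y|^2 .
\]
Here $r|\omega'|$ is understood to vanish outside $\cM$.
\end{lemma}

\begin{proof}
In the coordinates $(x,\phi)$ we have $\nabla^2\psi=dx_1^2+dx_2^2+O(r)$ on $\cM$. So, with $C$ independent of $\mu$, all vectors $V_1,V_2$ satisfy
\[
|\nabla^2\psi(V_1,V_2)|\le C\mu|V_1|\,|V_2|_g,\qquad\text{and also}\qquad|v|_g\le C\big(\mu+\mu^{-1}r|\omega'|\big).
\]
The term $h^2\Delta$ in \eqref{P} contributes $-\|h\nabla Y\|^2$, up to an error $C_\mu h\|h\nabla Y\|\|Y\|$ from derivatives of $g$. The transport contributes nothing. The last term contributes at most
\[
\int|v|_g|Y|^2+C\mu\|h\nabla Y\|\|Y\|+C_\mu h\|Y\|^2 .
\]
Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
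Take $\mu=1$. Then $\|Y(t)\|\le e^{Cht}\|Y(0)\|$, while $c\|B\|_{L^2}\le\|Y\|\le Ch^{-1}\|B\|_{L^2}$.
\end{proof}

From now on, fix $\mu$ with $C_0\mu\le\gamma_0/4$. Call a torus \emph{active} if $C_0\mu^{-1}r|\omega'|\ge\gamma_0/4$ on it. The active tori form a compact set which avoids the axis and on which $|\omega'|\ge c$. Decreasing $\mu$, we may assume that all tori labeled by $J_0$ are active. If $\cU$ contains the active part of the support of $Y$, Lemma \ref{energy} gives a constant $K>0$ with
\begin{equation}\label{coer}
\Re((z-P)Y,Y)\ge\tfrac12\|h\nabla Y\|^2+\big(\Re z-\tfrac12\gamma_0\big)\|Y\|^2-K\|Y\|_{L^2(\cU)}^2 .
\end{equation}

\subsection{Resonant cells}
Let $J$ be the smallest closed interval containing the active values of $\psi$. Given $A\geq1$, bisect $J$ repeatedly until the pieces have length $\ell\in[h/A,2h/A)$. We call these pieces \emph{$A$-cells}, and identify each with the shell of tori that it labels. Increasing $A$ refines the partition.

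\begin{defi}
Let $k\in\Z^2$ and let $I$ be an $A$-cell. The pair $(k,I)$ is \emph{$A$-resonant} at the frequency $\tau\in\R$ if $|k|\le A/h$ and $|k\cdot\omega-\tau|\le A^2h$ throughout $I$.
\end{defi}

Over $J$, expand $B$ in the $g$-orthonormal frame obtained by normalizing $\pa_r,\pa_\theta,\pa_\phi$. Then $Y$ has four scalar components, and $\cT$ acts on each as $u\cdot\nabla$. If $\cU$ is a union of $A$-cells, let $\Pi$ be the orthogonal projection which keeps, in each component, the span of the functions $\mathbf 1_I(\psi)e^{ik\cdot\vartheta}$ with $(k,I)$ resonant and $I\subset\cU$.

We work on a domain $\cO$ which is either $\R^3$ or a shell formed from consecutive cells. Put $\|Y\|_1^2=\|Y\|^2+\|h\nabla Y\|^2$ on $H^1_0(\cO)$, and let $\|\cdot\|_{-1}$ be the dual norm. The next lemma inverts the transport away from the resonant pairs. It is a variant of the level set estimates used for shear flows, as in \cite{CZG}.

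\begin{lemma}\label{cells}
There is $C$ such that for all large $A$, all $\tau$, every union $\cU$ of $A$-cells of $\cO$, and all $Y\in H_0^1(\cO)$,
\[
\|Y\|_{L^2(\cU)}\le\|\Pi Y\|+CA^{-1}\big(\|Y\|_1+\|h^{-1}(\cT-i\tau)Y\|_{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $w=\sum w_k(\psi)e^{ik\cdot\vartheta}$ be a component of $Y$. The modes with $|k|>A/h$ have norm at most $CA^{-1}\|Y\|_1$. By Poincar\'e's inequality, replacing each $w_k$ on each cell $I$ by its mean $w_{k,I}$ makes an error of the same size. It remains to bound
\[
\Sigma^2=\sum\ell\,|w_{k,I}|^2,
\]
where the sum runs over the nonresonant pairs in $\cU$ with $|k|\le A/h$.

For such a pair, put $m=h^{-1}(k\cdot\omega-\tau)$ and $m_*=\max_I|m|>A^2$. Since $|m''|\le CAh^{-2}$, the function $m$ is within $C/A$ of an affine function on $I$. Let $\chi_I$ be the positive arch of a sine vanishing at the ends of $I$, extended by zero. For large $A$ we then have
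\[
|m'|\le Cm_*/\ell\quad\text{on }I,\qquad\int_I\chi_I\,(m/m_*)^2\,d\psi\ge c\ell .
\]
Consider the test function
\[
Z=\sum w_{k,I}\,\chi_I\,m\,m_*^{-2}\,e^{ik\cdot\vartheta}.
\]
Because $m_*>A^2$, $h|k|\le A$ and $h/\ell\le A$, it satisfies $\|Z\|_1\le CA^{-1}\Sigma$. Up to a constant factor, its pairing with $h^{-1}(u\cdot\nabla-i\tau)w$ is
\[
\sum\overline{w_{k,I}}\int_I\chi_I\,(m/m_*)^2\,w_k\,d\psi .
\]
Replacing $w_k$ by $w_{k,I}$ once more, we obtain
\[
c\Sigma^2\le CA^{-1}\Sigma\,\|h^{-1}(\cT-i\tau)Y\|_{-1}+CA^{-1}\Sigma\,\|Y\|_1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{count}
If $(k,I)$ is $A$-resonant, then $|k\cdot\omega'|\le CA^3$ on $I$. The number of pairs $(k,I)$ such that $I$ contains an active torus and $(k,I)$ is $A$-resonant at some frequency is at most $C_Ah^{-2}$.
\end{lemma}

\begin{proof}
By the mean value theorem, $|k\cdot\omega'|\le2A^2h/\ell\le 2A^3$ somewhere on $I$. Also $k\cdot\omega'$ varies by at most $C|k|\ell\le C$ on $I$. If $I$ contains an active torus, then $|\omega'|\ge c$ there, so $k$ lies in a rectangle with sides $2A/h$ and $CA^3$. This leaves $C_Ah^{-1}$ choices of $k$ for each of $C_Ah^{-1}$ cells.
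\end{proof}

\subsection{From approximate to exact eigenvalues}
Fix a rectangle
\[
\cR=\{\gamma_0<\Re\zeta<C_1,\ |\Im\zeta|<C_1\},\qquad C_1>\gamma_0+5K,
\]
so large that the numbers $\zeta(\psi_\kappa,\kappa)$, $\kappa\in\cK$, lie in $\cR$ at distance at least $\gamma_0$ from its boundary. For $z=\zeta-i\tau/h$ with $\zeta\in\cR$, formula \eqref{P} gives
\begin{equation}\label{transport}
\|h^{-1}(\cT-i\tau)Y\|_{-1}\le\|(z-P)Y\|_{-1}+C\|Y\|_1 .
\end{equation}

\begin{prop}\label{perturb}
There are $A_0$ and $C$ with the following properties. Let $\cO$ be $\R^3$ or a shell formed from consecutive $A_0$-cells, and give $P$ the domain $H^2\cap H^1_0(\cO)$. Let $\cU$ be the union of the cells of $\cO$ that contain an active torus, and let $N$ be the number of pairs in $\cU$ that are $A_0$-resonant at $\tau$. Let $z=\zeta-i\tau/h$ with $\zeta\in\cR$.
\begin{enumerate}
\item[(a)] For all $Y$ in the domain, $\|Y\|_1\le C\|(z-P+2K\Pi)Y\|$.
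\item[(b)] For each $\eta>0$ there is $C_\eta$, independent of $h,\tau,\zeta$ and $\cO$, such that if $\operatorname{dist}(\zeta,\pa\cR)\ge2\eta$ and
\[
\|(z-P)Y\|<e^{-C_\eta(N+1)}\|Y\|
\]
for some $Y$, then $P$ has an eigenvalue within $\eta$ of $z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F=(z-P+2K\Pi)Y$. By Lemma \ref{cells} and \eqref{transport},
\[
\|Y\|_{L^2(\cU)}^2\le2\|\Pi Y\|^2+CA_0^{-2}\big(\|Y\|_1^2+\|F\|^2\big).
\]
Inserting this in \eqref{coer} gives $\Re(F,Y)\ge(c-CA_0^{-2})\|Y\|_1^2-C\|F\|^2$. This proves (a) for large $A_0$.

At $\zeta_1=\gamma_0+5K$, the operator $z-P+2K\Pi$ is coercive by \eqref{coer}, and its inverse has norm at most $1/(4K)$. By (a) and connectedness, it has a uniformly bounded holomorphic inverse $R(\zeta)$ on all of $\cR$. On the range of $\Pi$, which has dimension $4N$, consider
\[
\mathsf M(\zeta)=\mathrm{Id}-2K\Pi R(\zeta)\Pi .
\]
Then $\|\mathsf M\|\le C$ and $\|\mathsf M(\zeta_1)-\mathrm{Id}\|\le1/2$. If $\mathsf M(\zeta)Z=0$ with $Z\neq0$, then $R(\zeta)Z$ is an eigenfunction of $P$ with eigenvalue $z$. If instead $\mathsf M(\zeta)$ is invertible, then
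\[
(z-P)^{-1}=R+2KR\,\mathsf M^{-1}\Pi R .
\]
Suppose that no eigenvalue lies within $\eta$ of $z$. Then Lemma \ref{det} gives $\|(z-P)^{-1}\|\le e^{C_\eta(N+1)}$, which proves (b).
\end{proof}

\subsection{Most wave vectors are good}
Write $N(\tau)$ for the number $N$ of Proposition \ref{perturb} when $\cO=\R^3$. Let $a>0$ be small and let $A_1\ge2A_0^2$. In this subsection the constants do not depend on $a$ or $A_1$, and $h$ is small in terms of both.

Suppose that $hk\in\cK$, that $|\psi-\psi_k|\le2a\sqrt h$, and that $k'\in\Z^2$ satisfies
\begin{equation}\label{near}
|k'\cdot\omega(\psi)-E(k)|\le1,\qquad|k'\cdot\omega'(\psi)|\le ah^{-1/2}.
\end{equation}
Taylor's formula gives $|k\cdot\omega(\psi)-E(k)|\le C$ and $|k\cdot\omega'(\psi)|\le Cah^{-1/2}$. So by \eqref{nd} there is a constant $C_2$ with
\begin{equation}\label{close}
|k'-k|\le C_2ah^{-1/2}.
\end{equation}
We call $k\in\Z^2\cap h^{-1}\cK$ \emph{good} if it satisfies \eqref{dio} together with
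\begin{gather}
|E(k+l)-E(k)|>A_1h\qquad\text{for all }l\in\Z^2\text{ with }0<|l|\le C_2ah^{-1/2},\label{iso}\\
N(E(k))\le a^{-2}h^{-1/2}.\label{few}
\end{gather}

\begin{lemma}\label{good}
At most $Cah^{-2}$ points of $\Z^2\cap h^{-1}\cK$ fail to be good.
\end{lemma}

\begin{proof}
For real $k\in h^{-1}\cK'$, implicit differentiation gives
\[
\nabla_k\psi_k=-\frac{\omega'(\psi_k)}{k\cdot\omega''(\psi_k)},\qquad\nabla_kE=\omega(\psi_k).
\]
By \eqref{nd}, the derivative $\pa_{\mathbf e}\psi_k$ has constant sign and modulus at least $ch$. We count along the lattice lines parallel to $\mathbf e$, of which at most $Ch^{-1}$ meet $h^{-1}\cK$.

Suppose that a given $l$ violates \eqref{dio} for some $k$. Since $a$ is small, \eqref{nd} implies $|l\cdot\omega'|\ge c|l|$ on $J_0$. So $l\cdot\omega(\psi_k)$ is monotone along each line, with slope at least $ch|l|$ in modulus. Each line therefore has at most $1+Ca|l|^{-3}h^{-1}$ violations for this $l$. Summing over lines and over $l$, condition \eqref{dio} fails at no more than
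\[
Ch^{-1}\big(h^{-1/2}+ah^{-1}\big)\quad\text{points}.
\]

Next, we have
\[
E(k+l)-E(k)=\int_0^1l\cdot\omega(\psi_{k+tl})\,dt .
\]
If $l$ violates \eqref{iso} for some $k$, then $|l\cdot\omega|\le A_1h$ somewhere on $J_0$, and again $|l\cdot\omega'|\ge c|l|$ on $J_0$. The integral is then monotone along each line, with slope at least $ch|l|$ in modulus. Each line has at most $1+CA_1/|l|$ violations, so \eqref{iso} fails at no more than
\[
Ch^{-1}\big(a^2h^{-1}+A_1h^{-1/2}\big)\quad\text{points}.
\]

Finally, cut $J_0$ into $Ca^{-1}h^{-1/2}$ intervals of length at most $a\sqrt h$. Sort the $k$ satisfying \eqref{iso} into classes according to the interval containing $\psi_k$. Distinct $k,k'$ in one class have $|E(k)-E(k')|>A_1h$. Indeed, otherwise \eqref{near} would hold with $\psi=\psi_{k'}$, and \eqref{close} would contradict \eqref{iso}. Since $A_1\ge2A_0^2$, no pair is $A_0$-resonant at two frequencies from the same class. By Lemma \ref{count}, the sum of $N(E(k))$ over a class is at most $Ch^{-2}$. The sum over all classes is thus at most $Ca^{-1}h^{-5/2}$, and \eqref{few} fails for at most $Cah^{-2}$ of these $k$.
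\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix $0<\eta<\gamma_0/3$ and a small $a>0$. We will choose $A\ge A_0$ in terms of $\eta$ and $a$, and take $A_1$ to be a large fixed multiple of $A^6$. Then $h$ is taken small in terms of all of these. Let $k$ be good and $\tau=E(k)$. Let $\cO_k$ be the shell formed by the $A_0$-cells that meet $\{|\psi-\psi_k|\le a\sqrt h\}$.

\emph{Step 1: the resonances in $\cO_k$.} Let $A'\in\{A_0,A\}$, and let $(k',I)$ be $A'$-resonant at $\tau$ with $I$ in $\cO_k$. We claim that
\begin{equation}\label{alone}
k'=k\qquad\text{and}\qquad|\psi-\psi_k|\le CA'^3h\quad\text{on }I .
\end{equation}
For $\psi\in I$, Lemma \ref{count} gives $|k'\cdot\omega'(\psi)|\le CA'^3$. So \eqref{near} holds, and with it \eqref{close}. In particular $hk'\in\cK'$, and $|k'\cdot\omega''|\ge c/h$ on $J_0$. It follows that
\[
|\psi-\psi_{k'}|\le CA'^3h,\qquad|E(k')-k'\cdot\omega(\psi)|\le CA'^6h .
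\]
Hence $|E(k')-E(k)|\le A_1h$. Now \eqref{iso} forces $k'=k$, which proves the claim.

\emph{Step 2: an eigenvalue in the layer.} By \eqref{alone} with $A'=A_0$, the number $N$ for the domain $\cO_k$ is bounded independently of $h$. The error in Lemma \ref{quasi} tends to zero with $h$. So Proposition \ref{perturb}(b) gives an eigenfunction $Y\in H^2\cap H^1_0(\cO_k)$ of $P$, with $\|Y\|=1$ and eigenvalue $z'$ satisfying $|z'-z_k|\le\eta$.

\emph{Step 3: decay across the gap.} This is an estimate of Agmon type. Let $p(t)$ be the norm of $Y$ on $\{|\psi-\psi_k|\ge t\}$. Let $\chi_t$ be a function of $\psi$ that vanishes for $|\psi-\psi_k|\le t$, equals one for $|\psi-\psi_k|\ge t+h$, and has $j$th derivative $O(h^{-j})$. It commutes with $\cT$, so
\[
(P-z')(\chi_tY)=[P,\chi_t]Y=2h^2\pa_i(Y\pa_i\chi_t)-h^2Y\Delta\chi_t-\big(0,\ 2h\nabla^2\psi(\nabla\chi_t,B)\big).
\]
The right side has $\|\cdot\|_{-1}$ norm at most $Cp(t)$. From \eqref{coer} and \eqref{transport} we obtain
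\begin{equation}\label{cacc}
\|\chi_tY\|_1+\|h^{-1}(\cT-i\tau)(\chi_tY)\|_{-1}\le Cp(t).
\end{equation}
By \eqref{alone}, if $t\ge C_Ah$, no $A$-cell of $\cO_k$ meeting the support of $\chi_t$ belongs to a resonant pair. Lemma \ref{cells} therefore applies with $\Pi=0$, and gives
\[
p(t+h)\le\|\chi_tY\|\le C_3A^{-1}p(t),
\]
with $C_3$ independent of $A$ and $a$. Iterating up to $t_*=a\sqrt h/2$, we find for $A>C_3$ that
\[
p(t_*)\le(C_3/A)^{a/(3\sqrt h)} .
\]

\emph{Step 4: an eigenvalue in the whole space.} Extend $Z=(1-\chi_{t_*+h})Y$ by zero to $\R^3$. Then $Z\in H^2$ and $\|Z\|\ge1/2$. The error $(P-z')Z$ is supported where $\chi_{t_*}=1$, so \eqref{cacc} gives
\[
\|(P-z')Z\|\le C\|\chi_{t_*}Y\|_1\le C(C_3/A)^{a/(3\sqrt h)} .
\]
Choose $A$ with $\log(A/C_3)\ge6C_\eta a^{-3}$. By \eqref{few}, for small $h$ the right side is less than $e^{-C_\eta(N(\tau)+1)}\|Z\|$. Proposition \ref{perturb}(b), now with $\cO=\R^3$, gives an eigenvalue $z$ of $P$ with $|z-z_k|\le2\eta$. By Lemma \ref{constraint}, $hz$ is an eigenvalue of $L_\ve$.

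Thus \eqref{eig} holds, with $2\eta$ in place of $\eta$, for every good $k$. Since $a$ was arbitrary, Lemma \ref{good} completes the proof of (ii).
\end{proof}

The upper bound in \eqref{rate} follows from (i). The lower bound is trivial if $\gamma_*=0$. Otherwise, choose $(\psi_0,\kappa_0)$ with $\Re\zeta(\psi_0,\kappa_0)$ close to $\gamma_*$. Every neighborhood of $\kappa_0$ contains at least $ch^{-2}$ points $hk$, so for all small $h$ one of them satisfies \eqref{eig}.

\section{Proof of Corollary \ref{generic}: The generic case}

Take $\kappa=(\omega_2',-\omega_1')$. Then $\alpha$ is the mean of
\[
\omega_1'\omega_2'\,\nabla^2\psi(\nabla\theta,\pa_\theta)+(\omega_2')^2\,\nabla^2\psi(\nabla\theta,\pa_\phi)-\omega_1'\,\nabla^2\psi(\nabla\phi,v).
\]
In the coordinates $(x,\phi)$ we have $\nabla^2\psi=dx_1^2+dx_2^2-x_1\Gamma^1-x_2\Gamma^2$, where $\Gamma^j$ is the smooth bilinear form given by the Christoffel symbols of the Euclidean metric. Since $\pa_\theta=O(r)$ and $\nabla\theta=O(1/r)$, it follows that
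\[
\nabla^2\psi(\nabla\phi,v)=O(r),\qquad\nabla^2\psi(\nabla\theta,\pa_\theta)=r^2|\nabla\theta|^2+O(r).
\]
As $r\to0$, the mean of $r^2|\nabla\theta|^2$ tends to $c_1>0$, the mean of $\frac12(|\nabla x_1|^2+|\nabla x_2|^2)$ along the axis. The remaining term is
\[
\nabla^2\psi(\nabla\theta,\pa_\phi)=-\sum_j\frac{x_j}r\,\Gamma^j(r\nabla\theta,\pa_\phi).
\]
It converges uniformly to a function of $(\theta,\phi)$, whose mean we call $c_2$. Therefore
\[
\lim_{\psi\to0}\alpha=\omega_2'(0)\big(c_1\omega_1'(0)+c_2\omega_2'(0)\big),\qquad\text{while}\qquad D\,|\kappa\cdot\omega''|=O(\psi).
\]
If the quantities \eqref{axis} are nonzero at $\psi=0$, all tori near the axis are nondegenerate and satisfy \eqref{cond}. Each of these quantities is a nonzero polynomial in the $2$-jet of $\omega$ at the origin. So the requirement is open and dense in the $C^\infty$ topology, and \eqref{rate} gives the bounds on $\Lambda$.\qed

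\section{Proof of Theorem \ref{axi}: The axisymmetric case}

By \eqref{rate}, only the upper bound remains. Suppose that, along a sequence $h\to0$, there are eigenvalues $hz$ of $L_\ve$ with $\Re z\to\gamma>0$. We must show that $\gamma\le\gamma_*$. Write $z=\Re z-i\tau/h$. We use \eqref{coer}, Lemma \ref{count} and Proposition \ref{perturb}(a) on $\R^3$, with $\gamma_0=\gamma/2$ and $C_1>\gamma$. Their proofs do not involve $\psi_0$ or $\cK$.

Since $L_\ve$ commutes with rotations, we may choose the eigenfunction $B$ so that $Y=(B,h^{-1}B\cdot\nabla\psi)$ has a single azimuthal number. That is, its Fourier coefficients $Y_k(\psi)$ vanish except for one value of $k_2$. By hypothesis, $|\omega_1|\ge c$ near the active tori. So each cell of $\cU$ forms a resonant pair with at most one $k$ having this value of $k_2$.

\subsection{Passing to the limit}
By Proposition \ref{perturb}(a), $\Pi Y\ne0$. Choose a resonant pair $(k,I)$ in $\cU$ for which $\|Y_k\|_{L^2(I)}$ is largest, and normalize $Y$ so that this norm is $\sqrt h$. Fix an active $\psi_I\in I$, and put
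\[
s=(\psi-\psi_I)/h,\qquad\varrho=\exp\big(-\beta\sqrt{1+s^2}\,\big),\qquad0<\beta\le1 .
\]
The weight commutes with $\cT$, and $\|[P,\varrho]Y\|\le C\beta\|\varrho Y\|_1$. For every small $\beta$, Proposition \ref{perturb}(a) therefore gives
\begin{equation}\label{weighted}
\|\varrho Y\|_1^2\le C\|\Pi(\varrho Y)\|^2\le Ch\sum_{I'}\sup_{I'}\varrho^2\le C_\beta h .
\end{equation}

The quantities $hk$, $k\cdot\omega'(\psi_I)$ and $h^{-1}(k\cdot\omega(\psi_I)-\tau)$ are bounded, by resonance and Lemma \ref{count}. Passing to a subsequence, they converge to limits $\kappa$, $\nu_1$ and $\nu_0$, and $\psi_I$ converges to an active value $\psi_*$. Then $\kappa\cdot\omega'(\psi_*)=0$. Also $\omega_1(\psi_*)\ne0$, so $S_{\psi_*}$ is an interior torus. Locally uniformly in $s$,
\[
h^{-1}(k\cdot\omega-\tau)\to Q(s):=\nu_0+\nu_1s+\tfrac12\big(\kappa\cdot\omega''(\psi_*)\big)s^2 .
\]

By \eqref{weighted}, along a further subsequence, $e^{-ik\cdot\vartheta}Y$ converges weakly in $L^2_{\rm loc}(ds\,d\vartheta)$, and $Y_k$ converges locally uniformly in $s$ to a nonzero limit. For $l=(l_1,0)\neq0$, the $(k+l)$th Fourier coefficient of the equation $PY=zY$ shows that $h^{-1}l_1\omega_1Y_{k+l}$ is bounded as a distribution in $s$. Hence $Y_{k+l}\to0$, and the weak limit $(B^*,b^*)$ depends only on $s$. It lies in the class $\mathcal G$ of functions $f$ with $e^{-\beta|s|}f\in H^1(\R)$ for every $\beta>0$.

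Now test the equation against $e^{ik\cdot\vartheta}$ times a smooth compactly supported function of $s$, and move all derivatives onto the test function. In the limit we obtain, with coefficients evaluated at $\psi_*$,
\begin{equation}\label{limit}
(\gamma-\mathcal H)B^*=b^*v,\qquad(\gamma-\mathcal H)b^*=-2\big\langle\nabla^2\psi(\nabla\psi,\pa_sB^*)+i\nabla^2\psi(n,B^*)\big\rangle,
\end{equation}
where $\mathcal H=D(\pa_s+iW/D)^2-G-iQ$ acts on each frame component.

\subsection{The limiting system}
We claim that if $0\neq f\in\mathcal G$ and $\mathcal Hf=\lambda f$, then
\begin{equation}\label{ho}
\Re\lambda\le-\tfrac12|D\,\kappa\cdot\omega''|^{1/2}-G .
\end{equation}
If $\kappa\cdot\omega''=0$, test the equation with $e^{-2\beta|s|}\bar f$ and take real parts. This gives $\Re\lambda\le-G+D\beta^2$, and we let $\beta\to0$.

If $\kappa\cdot\omega''\neq0$, a real translation of $s$ and multiplication by $e^{iWs/D}$ reduce the equation to Weber's. At each end of the line, its solutions behave like $e^{\pm\sigma s^2/2}$ times a power of $s$, with $\sigma=\sqrt{i\kappa\cdot\omega''/(2D)}$. Since $\Re\sigma>0$ and $f\in\mathcal G$, the function $f$ decays at both ends, and so it is a Hermite function. Then $\Re\lambda=-(2j+1)D\Re\sigma-G$ for an integer $j\geq0$, which proves \eqref{ho}.

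In particular, $\gamma-\mathcal H$ is injective on $\mathcal G$. The first equation of \eqref{limit} then shows that $B^*=fv$ for a scalar $f\in\mathcal G$. By \eqref{cancel}, the system becomes
\[
(\gamma-\mathcal H)f=b^*,\qquad(\gamma-\mathcal H)b^*=q^2f,\qquad q=\sqrt{-2i\alpha}.
\]
If $q=0$, then $b^*=0$ and $f=0$, a contradiction. So one of the functions $b^*\pm qf$ is nonzero, and it satisfies $\mathcal H(b^*\pm qf)=(\gamma\mp q)(b^*\pm qf)$. By \eqref{ho} and \eqref{zeta}, we conclude that $\gamma\le\Re\zeta(\psi_*,\kappa)$.

Finally, $\Re\zeta$ is continuous on the set of pairs $(\psi,\kappa)$ with $\omega'(\psi)\neq0$ and $\kappa\perp\omega'(\psi)$. Since $S_{\psi_*}$ is a limit of nondegenerate tori, $\gamma\le\gamma_*$.\qed

\appendix

\section{A bound for holomorphic matrices}

We record a standard consequence of Harnack's inequality, in the form used in Proposition \ref{perturb}.

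\begin{lemma}\label{det}
Let $\cR\subset\mathbb C$ be an open rectangle, and let $\zeta_1\in\cR$, $C_*\ge2$ and $\eta>0$. There is $C_\eta$ with the following property. Let $\mathsf M$ be a holomorphic $\nu\times\nu$ matrix on $\cR$ with $\|\mathsf M\|\le C_*$ and $\|\mathsf M(\zeta_1)-\mathrm{Id}\|\le1/2$. Suppose that $\zeta_0\in\cR$, that $\operatorname{dist}(\zeta_0,\pa\cR)\ge2\eta$, and that $\mathsf M$ is invertible for $|\zeta-\zeta_0|<\eta$. Then $\|\mathsf M(\zeta_0)^{-1}\|\le e^{C_\eta\nu}$.
\end{lemma}

\begin{proof}
The function $w=\nu\log C_*-\log|\det\mathsf M|$ is nonnegative and superharmonic on $\cR$, and $w(\zeta_1)\le\nu\log(2C_*)$. Let $\mathcal D$ be the closed disc of radius $\eta/2$ about $\zeta_0$. The minimum principle on $\cR\setminus\mathcal D$ gives $w(\zeta_1)\ge c_\eta\min_{\mathcal D}w$. Here $c_\eta>0$ is a lower bound, uniform in $\zeta_0$ by compactness, for the harmonic measure of $\mathcal D$ seen from $\zeta_1$. Since $w$ is harmonic for $|\zeta-\zeta_0|<\eta$, Harnack's inequality gives
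\[
w(\zeta_0)\le3\min_{\mathcal D}w\le 3c_\eta^{-1}\nu\log(2C_*).
\]
To conclude, note that $\|\mathsf M^{-1}\|\le\|\mathsf M\|^{\nu-1}/|\det\mathsf M|\le e^{w}$.
\end{proof}

\end{document}
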